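\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{tikz}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\emin}{\eps_{\min}}
\newcommand{\emax}{\eps_{\max}}

\title{The $k$-opt Neighborhood for the Traveling Salesman Problem in the Euclidean Plane Is PLS-Complete for All $k\ge 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A traveling salesman tour is $k$-optimal if it cannot be shortened by replacing at most $k$ edges. The $k$-opt algorithm may need exponential time to reach such a tour, but this does not rule out a faster way of finding one. Hardness for all algorithms, that is, PLS-completeness, has been established only for large $k$ and for specially designed metrics. We prove that finding a $k$-optimal tour is PLS-complete for every fixed $k\ge4$, even if the cities are points in the plane and distances are Euclidean. For these $k$ this answers a question of Englert, R\"oglin, and V\"ocking. In the Euclidean plane only $k=2$ and $k=3$ remain open.
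\end{abstract}

\section{Introduction}

In the traveling salesman problem (TSP) we look for a shortest tour through a given set of cities. The most successful heuristics for it rely on local search. The basic one is the $k$-opt algorithm, which replaces up to $k$ edges of the current tour as long as this makes the tour shorter. Its output is called \emph{$k$-optimal}.

One can ask two questions about the cost of reaching a $k$-optimal tour. The first is how many iterations the $k$-opt algorithm needs. Heimann, Hoang, and Hougardy showed that from a bad initial tour it needs exponentially many under every pivot rule. They proved this \emph{all-exp property} for $k\ge5$ in~\cite{HHH24}, for $k\in\{3,4\}$ in~\cite{HHH25}, and for $k=2$ in~\cite{HHH26}.

The second question is whether \emph{any} algorithm finds a $k$-optimal tour in polynomial time. Such an algorithm may choose its own initial tour, or avoid local search altogether, so the all-exp property does not apply to it. The appropriate notion of hardness is completeness for the class PLS of Johnson, Papadimitriou, and Yannakakis~\cite{JPY}. Krentel~\cite{Kre} gave a PLS-completeness proof for $k$ in the thousands. Heimann, Hoang, and Hougardy~\cite{HHH24} pointed out a gap in that proof and obtained the result for $k\ge17$; we recall that they later announced $k\ge15$.

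These results are far from the setting in which $k$-opt is used, since $k$ is large and the distances can be chosen freely. In applications $k$ is small and the cities are often points in the plane. Englert, R\"oglin, and V\"ocking~\cite[Section~7]{ERV} raised the question of whether Krentel's hardness result carries over to the Euclidean metric.

\subsection{Our contribution}

We show that hardness holds in dimension two, and already for four edges.

\begin{theorem}[Main Theorem]\label{thm:main}
For every fixed $k\ge4$, finding a $k$-optimal tour for a set of points in the Euclidean plane is PLS-complete.
\end{theorem}

One reduction serves all values of $k$.

\begin{theorem}\label{thm:red}
Given a Max-Cut instance of maximum degree five, one can compute in polynomial time a set $P\subseteq\mathbb Z^2$ such that every $4$-optimal tour of $P$ can be turned into a locally optimal cut in polynomial time.
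\end{theorem}

Hence, unless all problems in PLS can be solved in polynomial time, every heuristic that guarantees a $4$-optimal tour needs superpolynomial time on some planar Euclidean instances. The same then holds in every higher dimension and for the metric TSP. Our proof does not cover $k\in\{2,3\}$, and we do not claim that the reduction is tight.

There are two main obstacles. First, a PLS-reduction has to control \emph{all} local optima, and in the plane no edge can be forbidden by giving it a large weight. We show that the unwanted edges of a $4$-optimal tour line up along almost straight trails, and we place the points so that these trails have nowhere to end. Second, a change of four edges has little reach, and yet it must account for all edges at a vertex of a non-planar graph. We represent a Boolean variable by a long closed curve that the tour enters at one of two distant places. Changing the entry point takes exactly four edges, and other signals can cross the curve without affecting it.

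\subsection{Related work}

Papadimitriou~\cite{Pap92} proved PLS-completeness for a variant of the Lin--Kernighan heuristic~\cite{LK} with general distances. For the Euclidean plane, Englert, R\"oglin, and V\"ocking~\cite{ERV} constructed exponentially long runs of $2$-opt under a particular pivot rule. Manthey, Morawietz, van Rhijn, and Sommer~\cite{MMRS} proved PLS-hardness of Euclidean clustering problems in unbounded dimension.

Several of our ingredients have precedents. Like~\cite{HHH24,HHH25}, we start from Max-Cut with bounded degree and encode a bit by the side from which the tour visits a gadget. Chains of close points go back to Papadimitriou's NP-hardness proof~\cite{Pap77}. Splitting a tour and rejoining it elsewhere is the non-sequential move of Lin and Kernighan~\cite{LK}; see also Karp's patching~\cite{Karp}. Our count of long edges is a crude form of a packing argument of Chandra, Karloff, and Tovey~\cite{CKT}. The use of a circuit with tiny weights that reads some variables and breaks ties for others is due to Monien and Tscheuschner~\cite{MT} and Els\"asser and Tscheuschner~\cite{ET}.

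\subsection{Outline of the paper}

Section~\ref{sec:prelim} fixes the terminology, and Section~\ref{sec:idea} explains the idea of the reduction. The point set is defined in Section~\ref{sec:constr}. In Section~\ref{sec:standard} we determine the shape of its $4$-optimal tours, and in Section~\ref{sec:correct} we show that they encode locally optimal cuts. Section~\ref{sec:concl} discusses the open cases.

\section{Preliminaries}\label{sec:prelim}

We write $|ab|$ for the Euclidean distance of the points $a$ and $b$. All constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ are absolute.

\subsection{Local search problems}

In a \emph{local search problem}, every instance has a set of solutions of polynomial size, each with an integer value and a set of neighbors. The task is to find a solution without a better neighbor. The problem is in \emph{PLS} if in polynomial time one can compute some solution, evaluate a solution, and find a better neighbor whenever there is one. A \emph{PLS-reduction} consists of two polynomial-time maps. The first transforms instances, and the second transforms solutions back so that local optima go to local optima. A problem in PLS is \emph{PLS-complete} if all problems in PLS reduce to it.

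\subsection{Euclidean TSP/\texorpdfstring{$k$}{k}-opt}

An instance is a finite set $P\subseteq\mathbb Q^2$, which we may scale to have integer coordinates. A \emph{$k$-swap} turns a tour into another tour by replacing at most $k$ edges. Its \emph{gain} is the decrease in length. The neighbors of a tour arise from the $k$-swaps of positive gain, and a tour without neighbors is \emph{$k$-optimal}.

For fixed $k$ this problem is in PLS. Indeed, if the coordinates are $b$-bit integers, then a gain is an algebraic integer with at most $4^k$ conjugates, each of absolute value at most $k2^{b+3}$. A nonzero gain therefore has absolute value at least $(k2^{b+3})^{-4^k}$. Rounding the distances to polynomially many bits lets us recognize positive gains, and gives an integer objective that decreases with each of them.

To \emph{exchange} two distinct tour edges $ab$ and $cd$ means to replace them by $ac$ and $bd$. The result is a tour or a pair of disjoint cycles, where we allow cycles with one or two points.

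\begin{lemma}\label{lem:basic}
Let $T$ be a $4$-optimal tour of a set of points that are not all on a line.
\begin{enumerate}[(a)]
\item No two edges of $T$ meet in a point that is interior to one of them.
\item Suppose an exchange has gain $\Delta>0$. Then it yields two cycles, and for any edges $yy'$ and $zz'$ on different cycles,
\[\Delta\le |yz|+|y'z'|-|yy'|-|zz'|\le 2|yz|.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds for all $2$-optimal tours; it is due to Flood~\cite{Flo}, see also~\cite{BH}. For (b), the exchange cannot yield a tour, since $T$ is $2$-optimal. Replacing $yy',zz'$ by $yz,y'z'$ joins the two cycles, and the two steps together form a $4$-swap. The last bound is the triangle inequality.
\end{proof}

We also use the following estimate. If $p$ and $q$ are vectors of length at least $\ell$ with unit vectors $\hat p$ and $\hat q$, then
\begin{equation}\label{eq:angle}
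|p|+|q|-|p-q|\ \ge\ \ell\,(2-|\hat p-\hat q|)\ \ge\ \ell\,|\hat p+\hat q|^2/4 .
\end{equation}

\subsection{Max-Cut/Flip}

An instance is a simple graph $(V,E)$ with positive integer edge weights $w$, and we assume $E\neq\emptyset$. A \emph{cut} is a vector $x\in\{\pm1\}^V$. Flipping the sign of $x_u$ increases the weight of the cut by $\sum_{uv\in E}w_{uv}x_ux_v$. We call $u$ \emph{unhappy} if this number is positive. A cut is locally optimal if no vertex is unhappy.

\begin{theorem}[Els\"asser and Tscheuschner~\cite{ET}]\label{thm:ET}
Finding a locally optimal cut is PLS-complete for graphs of maximum degree five.
\end{theorem}

\section{Overall construction idea}\label{sec:idea}

Almost all points of $P$ lie densely on disjoint closed curves, called \emph{loops}. At a \emph{junction}, two loops run along the horizontal sides of a tiny, almost square rectangle, and there are no points inside these sides. Replacing the horizontal sides by the vertical ones \emph{opens} the junction and merges the loops. Every loop except one \emph{owns} two junctions, and exactly one of them will be open. The loop is then a Boolean variable that can be flipped by a $4$-swap.

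Two variables interact where their junctions share a corner. At such a corner we put two very close points, a \emph{twin}; see Figure~\ref{fig:guest}. Each of the two junctions prefers one order of visiting the twin, depending on whether it is open. The two junctions lie on opposite sides of a loop, but the variable of that loop plays no role. So a chain of variables, a \emph{wire}, can cross any loop.

Every vertex of the Max-Cut instance becomes a variable and every edge becomes a wire. If the edge is not in the cut, then some twin on its wire is in conflict with a junction, at a cost proportional to the weight of the edge. Moving the conflict along the wire costs nothing to first order, so it might remain far from the vertex that could profit from it. To prevent this we add a circuit with much smaller weights. It finds an unhappy vertex and drives the conflicts on the incident wires towards it.

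\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=1]
\fill[gray!15] (0,0) rectangle (3,1.6);
\fill[gray!15] (-1.6,-1.6) rectangle (0,0);
\node at (1.5,0.8) {host $H$};
\node at (-0.8,-0.7) {guest $G$};
\draw[dashed] (0,1.6)--(0,-1.6) (-1.6,0)--(-1.6,-1.6);
\draw[very thick,red] (3,0)--(0.15,-0.15)--(-0.15,0.15)--(-1.6,0) (0,-1.6)--(-1.6,-1.6);
\draw[thick] (-1.6,0)--(-1.8,0.2)--(-1.85,-1.55)--(-2.9,-2.43);
\draw[thick] (-1.6,-1.6)--(-2.68,-2.68);
\draw[thick] (0,-1.6)--(0.2,-1.8)--(-1.55,-1.85)--(-2.43,-2.9);
\foreach \p in {(0.15,-0.15),(-0.15,0.15),(-1.6,0),(0,-1.6),(-1.6,-1.6)} \fill \p circle (1.6pt);
\node at (-1.4,0.3) {$q_1$};
\node at (0.35,-1.45) {$q_2$};
\node at (-1.3,-1.35) {$q_3$};
\end{tikzpicture}
\caption{Two closed junctions that share a corner, not to scale. The twin has sign $s_G=-1$. The black paths carry densely spaced points.}
\label{fig:guest}
\end{figure}

\section{Construction}\label{sec:constr}

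We first describe a topological drawing, the \emph{blueprint}, and then give it coordinates.

\subsection{Loops, junctions, and wires}

The blueprint contains pairwise disjoint simple closed curves $L_0,L_1,\dots$, the \emph{loops}, numbered in the order of their creation. We call $L_0$ the \emph{root} and the other loops \emph{islands}. An island encloses nothing at the time of its creation.

A \emph{junction} is a small quadrilateral. Two opposite sides, its \emph{horizontal} sides, lie on two different loops, and it meets the loops nowhere else. The other two sides are \emph{vertical}. The later of the two loops is the \emph{owner} of the junction and the earlier one is its \emph{parent}. Every island owns exactly two junctions.

Junctions are disjoint, with one exception. Let $p$ be a corner that belongs to only one junction $H$, and let $L$ be the loop through $p$. We may \emph{attach} at $p$ a new junction $G$ with parent $L$ and corner $p$. The horizontal sides of $G$ and $H$ leave $p$ in opposite directions along $L$, and $G$ and $H$ lie on opposite sides of $L$. We call $G$ a \emph{guest} and $H=H(G)$ its \emph{host}. Junctions that are not guests are \emph{top junctions}. A top junction together with its guests, their guests, and so on, is a \emph{knot}.

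A corner that belongs to only one junction is a \emph{terminal}. Deleting the horizontal sides from the loops leaves curves between terminals, the \emph{arcs}. Let $\Gamma$ be the plane multigraph with the knots as vertices and the arcs as edges.

\paragraph{Laying a wire.}
Let $p$ and $q$ be terminals of junctions $H$ and $H'$ in different knots. Take a simple curve from $p$ to $q$ that otherwise avoids all junctions and crosses loops transversally. It starts on the side of the loop through $p$ that is opposite to $H$, and ends likewise at $q$. The crossings cut the curve into pieces. Replace the pieces by thin new islands $I_1,\dots,I_j$. Each $I_i$ owns a junction at the start of its piece, its \emph{tail}, and one at the end, its \emph{head}. Their parents are the loops on which the piece starts and ends. The junctions are placed as follows.
\begin{itemize}
\item The tail of $I_1$ is attached at $p$, and the head of $I_j$ is attached at $q$.
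\item For $i<j$, the head of $I_i$ is a new top junction. The tail of $I_{i+1}$ is attached at one of its corners on the crossed loop.
\end{itemize}

The \emph{parity} of a junction is the parity of the number of loops that enclose its interior. It does not change when islands are added. A guest and its host have different parities, and the two junctions owned by an island have the same parity. This gives the following.

\begin{observation}\label{obs:parity}
The number $j$ of islands on a wire is odd if and only if $H$ and $H'$ have the same parity.
\end{observation}

\subsection{The blueprint of a Max-Cut instance}

\paragraph{Vertices and data wires.}
Start with the root. For each $u\in V$ add an island outside the root that owns two top junctions $J_u^1,J_u^2$ with parent $L_0$. Properly color $E$ with six colors, which is possible in polynomial time by Vizing's theorem~\cite{MG}. For each edge $uv$ lay a \emph{data wire}. It joins terminals of $J_u^1$ and $J_v^1$ if the color of $uv$ is at most three, and terminals of $J_u^2$ and $J_v^2$ otherwise. At least one corner of each $J_u^1$ remains a terminal. The guests created so far are the \emph{data guests}.

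\paragraph{Targets.}
For a cut $x$ we define a \emph{target} $t_J(x)\in\{\pm1\}$ for every junction $J$ owned by an island of a data wire. Suppose $x$ has an unhappy vertex, and let $u$ be the first one. For an edge $uv$, let $\xi=x_v$ if its wire ends at $J_v^1$, and $\xi=-x_v$ otherwise. Follow the wire from $v$ to $u$. The two junctions of the $i$th island on the way get the targets $(-1)^{i-1}\xi$ and $(-1)^i\xi$, in the order in which they are met. All other targets are $+1$.

\paragraph{Gates and control wires.}
We read $+1$ as true. Construct a circuit of polynomial size with input $x$ that has an output gate for every data guest $G$. This gate computes $-t_G(x)$ if $G$ is even, and $t_G(x)$ if $G$ is odd. We use NOR gates with one or two inputs. Every $x_u$ is used at most once, every gate is used at most twice, and output gates feed no other gate.

For each gate $h$ add an island outside the root that owns two top junctions $J_h^1,J_h^2$ with parent $L_0$. For each connection of the circuit, from a vertex or gate $h$ to a gate $h'$, lay a \emph{control wire} from a terminal of $J_h^1$ to a terminal of $J_{h'}^1$. Finally, consider a data guest $G$ with output gate $h$. Lay two control wires from terminals of $J_h^1$ to the two corners of $G$ that are adjacent to the corner it shares with its host. The last guests of these two wires are the \emph{steering guests} of $G$.

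\paragraph{Strengths.}
Every guest gets a \emph{strength}. On the data wire of $uv$ it is $w_{uv}$. Number the gates and the islands of the control wires by $1,\dots,N$, increasingly in the direction of the circuit. The tail of the control wire island with number $i$ has strength $10^{-i}$. So has the last guest of every wire that enters the gate with number $i$. Steering guests have strength $10^{-N-1}$. Let $W\geq 1$ be the sum of all strengths.

\begin{lemma}\label{lem:blueprint}
The blueprint can be constructed in polynomial time. Every arc joins two different knots, and $\Gamma$ is connected and stays connected when any one vertex is deleted.
\end{lemma}
\begin{proof}
We fix the curves of all data wires in advance. They follow shortest paths in the dual of the current graph $\Gamma$, and any two of them cross at most once in each face. A crossing of two curves makes the later curve cross an island twice. So the number of islands is polynomial. We then do the same for all control wires.

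The root with its knots is a cycle. A new top junction subdivides an edge, and a new island adds two edges between two different knots. Both operations preserve the remaining claims.
\end{proof}

\subsection{Junction gadgets}

Each junction $J$ will be almost a square, with a reference point $O_J$. In this subsection it is a unit square and $O_J$ is the origin. A top junction is the square $[-\frac12,\frac12]^2$. For a guest, $O_J$ is the corner shared with the host. We use \emph{local coordinates}, obtained by reflecting the axes so that the host lies in the first quadrant. The guest is then $[-1,0]^2$, with further corners
\[q_1=(-1,0),\qquad q_2=(0,-1),\qquad q_3=(-1,-1).\]
Let $Q_J$ be the square itself if $J$ is a top junction, and the quadrant $[-1,\infty)^2$ if $J$ is a guest.

The \emph{frame} of $J$ leads the arcs away from $J$. It has one polygonal path starting at each terminal of $J$. At a corner where a guest $G$ is attached to $J$, it has one path for each path in the frame of $G$. The paths are disjoint apart from common starting points, and they satisfy the following conditions.
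\begin{enumerate}[(F1)]
\item Every path has at least three pieces. The last one, its \emph{ray}, starts at distance $3/2$ from $O_J$ and points directly away from $O_J$. The rays of a guest have directions within $5^\circ$ of $(-1,-1)$.
\item At a terminal the path starts along the outward diagonal of the square. At a corner with a guest $G$, the paths start in the directions of the rays of $G$.
\item A path meets $Q_J$ only in its starting point. Before its ray it stays within distance $2$ of $O_J$, and for a guest it stays within distance $1/5$ of the square.
\end{enumerate}
Such paths are obtained by going around the square as in Figure~\ref{fig:guest}. Only top junctions and data guests are hosts, so guests are nested to depth at most two. There are thus finitely many types of junctions, according to what is attached at which corner. For each type we fix a frame with rational vertices whose rays have rational unit directions.

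\subsection{Construction of the TSP instance}

\paragraph{The global drawing.}
Draw $\Gamma$ with its given embedding so that each knot is a point, which will be the point $O_J$ of its top junction $J$. Each edge is a polygonal path with at least one bend, and the edges leave $O_J$ in the directions of the corresponding rays of $J$. We can do this with integer coordinates of polynomial magnitude. Subdivide the edges, take a straight-line grid drawing~\cite{FPP}, refine the grid, and reroute the $O(1)$ edges in a small disc around each knot.

A \emph{picture} is a plane straight-line graph with at most $M$ nodes and diameter at most $M$, in which every node has distance at least $1/M$ from all other nodes and from all segments not incident with it. Two segments at a node then form an angle of at least $1/M^2$. We choose a polynomially bounded integer $M$ for which the global drawing is a picture. We also let $M$ exceed the number $m$ of junctions and a sufficiently large absolute constant.

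\paragraph{Parameters.}
Let $\eps_G$ be $\lambda$ times the strength of the guest $G$, where $\lambda>0$ is fixed below. Let $\emin$ and $\emax$ be the extreme values of $\eps_G$. Their ratio does not depend on $\lambda$. Put
\[\mu=M^{-10},\qquad \gamma=\mu^{100},\qquad \eta=\gamma/M,\qquad \beta=\gamma\,\emin/\emax\le\gamma/10 .\]
Number the junctions $1,\dots,m$ so that hosts precede their guests. The $i$th junction $J$ has \emph{size} $g_J=\beta^i$.

A junction $J$ owned by $L_i$ has \emph{cost} $\omega_J=20W\lambda i$. For a gate $h$ with two inputs we increase the cost of $J_h^1$ by $2\eps$, where $\eps$ is the common value $\eps_G$ of the last guests of its two input wires. We choose $\lambda$, with polynomially many bits, so that all $\omega_J$ and all $\eps_G$ are at most $\beta^{m+2}$.

\paragraph{Placing the junctions.}
A top junction $J$ is the axis-parallel rectangle with center $O_J$, width $g_J$, and height $g_J+\omega_J/2$. A guest $G$ is the parallelogram whose horizontal and vertical sides at $O_G$ are, in local coordinates,
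\[g_G\,(-\cos\theta,\ \sin\theta)\qquad\text{and}\qquad (g_G+\omega_G/2)\,(\sin\theta,\ -\cos\theta).\]
For data guests $\theta=0$, so all hosts are axis-parallel rectangles. For the last guest of a control wire $\tan(\theta/2)=\gamma$, and for its other guests $\tan(\theta/2)=-\gamma$. In these three cases,
\[\kappa_G:=\cos\theta+\sin\theta\]
equals $1$, $1+2\gamma+O(\gamma^2)$, and $1-2\gamma+O(\gamma^2)$, respectively.

Scale the frame of $J$ by $g_J$ and place it at $O_J$. The corners of $J$ are within $O(\gamma g_J)$ of those of the square, and we translate the first segment of each path along with its corner. Each ray lies on a first segment of the host's frame or of the global drawing, and we end it at the far end of that segment. Joining these pieces turns every arc into a polygonal path between two terminals. Its segments are the \emph{walls}, and its inner vertices are the \emph{bends}.

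The \emph{picture of $J$} is its frame, with the rays cut off at distance $5g_J$ from $O_J$, measured in units of $g_J$. If $J$ is a guest, we add $O_J$ as an isolated node.

\paragraph{The points.}
The set $P$ consists of the following points.
\begin{itemize}
\item All terminals and bends.
\item On each ray of a junction $J$, the points at distance $\frac32g_J(1+\eta)^i$ from $O_J$, for $i=1,2,\dots$
\item On each other wall, the points that divide it into $1/\eta$ equal parts.
\item For each guest $G$, the two points $O_G\pm\eps_G(-1,1)$ in local coordinates. They form the \emph{twin} of $G$.
\end{itemize}
A ray carries $O(\eta^{-1}\log(M/\beta^m))$ points. So $P$ has polynomially many points, their coordinates are rationals with polynomially many bits, and $P$ can be computed in polynomial time.

\section{Every 4-optimal tour is standard}\label{sec:standard}

\begin{definition}
A tour of $P$ is \emph{standard} if it consists of
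\begin{itemize}
\item for each arc, a path through its points whose ends are its two terminals;
\item for each twin, the edge between its two points;
\item for each junction, either its two horizontal sides or its two vertical sides. At a shared corner, the side of the host ends in one point of the twin and the side of the guest in the other.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:standard}
Every $4$-optimal tour of $P$ is standard.
\end{theorem}

For the rest of the paper let $T$ be a $4$-optimal tour of $P$. A \emph{wall edge} joins consecutive points of a wall, and it is \emph{missing} if it is not in $T$. A \emph{chord} is an edge of $T$ that is not a wall edge. An inner point of an arc is incident with equally many chords and missing wall edges. By Lemma~\ref{lem:basic}(a), \emph{no chord joins two points of the same wall}.

\subsection{Confined junctions}

A junction $J$ is \emph{confined} if all chords with an endpoint within $6g_J$ of $O_J$ have both endpoints within $4g_J$ of $O_J$, with exactly one exception if $J$ is a guest. The exceptional chord is the \emph{lead}. Its \emph{near end} must be within $4g_J$ of $O_J$. Its \emph{far end} must be within $\mu g_H$ of a corner of the host $H$ that is adjacent to $O_J$.

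The first lemma takes us from the scale of a host down to that of its guest.

\begin{lemma}\label{lem:confine}
Let $R=\mu$ if $J$ is a top junction, and $R=\mu g_H$ if $J$ is a guest with host $H$. Suppose that all chords with an endpoint within $R$ of $O_J$ have both endpoints within $R/2$ of $O_J$, with exactly one exception if $J$ is a guest. Suppose that this exception joins a point within $R/2$ of $O_J$ to a point within $R$ of an adjacent corner of $H$. Then $J$ is confined.
\end{lemma}
\begin{proof}
Among the chord endpoints within $R$ of $O_J$, let $p$ have the largest distance $r$ from $O_J$, and assume $r>4g_J$. Then $p$ lies on a ray of $J$. Let $p'$ and $p''$ be the next two points on this ray towards $O_J$. The outer neighbor of $p$ on the ray has no chord, so it is joined to $p$ in $T$. Hence $p$ has exactly one chord $pa$, and $pp'$ is missing. Orient $T$ so that $a$ follows $p$, and let $b$ follow $p'$. Replacing $pa$ and $p'b$ by $pp'$ and $ab$ is a $2$-swap. We show that its gain is positive.

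Let $z$ be the other end of any chord at $p$ or $p'$. Then $z$ lies on another ray at distance at most $r$ from $O_J$, or within $2g_J<r/2$ of $O_J$, or it is the far end of the exceptional chord. Let $n$ be the unit vector from $p$ towards $O_J$. Distinct rays form angles $\Omega(1)$, and in the third case (F1) shows that $z-p$ forms an angle of at most $51^\circ$ with $n$. So in all cases
\[|pz|=\Omega(r)\qquad\text{and}\qquad \langle z-p,n\rangle=\Omega(|pz|).\]
If $b=p''$, the gain is $(|pa|-|p''a|)-(|pp'|-|p'p''|)=\Omega(\eta r)-O(\eta^2r)>0$. Otherwise $p'b$ is a chord. By~\eqref{eq:angle} the gain is then at least $|pa|+|pb|-|ab|-2|pp'|\ge\Omega(r)-2\eta r>0$.
\end{proof}

\subsection{Beams}\label{sec:beams}

In this subsection we consider one of two situations. Either the picture is the global drawing and $\mathcal C$ is the set of all chords. Or it is the picture of a confined junction $J$, and $\mathcal C$ is the set of chords with an endpoint within $6g_J$ of $O_J$. Lengths are measured in the units of the picture. If $J$ is a guest, we call $O_J$ the \emph{twin node}, and we treat the far end of the lead as an extra node $\infty$. Every other endpoint of a chord in $\mathcal C$ lies on a segment of the picture or within $\gamma$ of a node, and its wall edges have length at most $\gamma$.

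Put $\rho_i=\mu^{5-i}$ for $0\le i\le4$. The \emph{core} of a node of the picture is the disc of radius $\rho_0$ around it. Take the chords in $\mathcal C$ and the missing wall edges at their endpoints other than $\infty$, and discard those that lie inside a core. At each point outside the cores, other than $\infty$, pair the chords with the missing wall edges. This splits the edges into alternating trails, which we call \emph{beams}. A beam contains a chord, and it is either closed or ends on both sides in a core or at $\infty$. Let $B$ be the multigraph on the nodes that has an edge for each beam between two different nodes.

We will verify the following condition in Section~\ref{sec:resolve}.
\begin{itemize}
\item[(E)] Let $ab,cd\in\mathcal C$ be distinct, with $|ac|\le1/3$ and with neither $a$ nor $c$ in the core of the twin node. Then $|ab|+|cd|\le|ac|+|bd|+O(\gamma)$.
\end{itemize}

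\begin{lemma}\label{lem:beams}
Suppose that (E) holds.
\begin{enumerate}[(a)]
\item No beam is closed. The directions of the chords along a beam differ by $O(\mu^{19})$, and the beam stays within $\mu^{18}$ of the segment between its ends.
\item Let $z$ be a node of the picture other than the twin node. If its core contains an odd number of terminals, then $z$ has degree one in $B$. Otherwise it has degree zero or two, and in the latter case the two beams leave $z$ in opposite directions up to an angle $O(\sqrt\mu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $ab$ and $cd$ be as in (E), both of length at least $\ell$, and let $e$ and $f$ be the unit vectors of $b-a$ and $d-c$. As $|bd|\le|(b-a)-(d-c)|+|ac|$, inequality~\eqref{eq:angle} gives
\begin{equation}\label{eq:turn}
|e+f|^2=O\big((|ac|+\gamma)/\ell\big).
\end{equation}

(a) A chord of a beam either joins two different cores, or has an endpoint on a segment outside the cores. In the second case its other endpoint is not on the same wall. So its length is at least $\rho_0/M^2\ge\mu^6$.

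Cover the picture by a grid of $O(M^2\mu^{-12})$ squares of side $\mu^6/4$. Two chords of beams cannot join the same pair of squares, since their exchange would gain more than $\mu^6$ and violate (E). Here we take $a$ and $c$ in a square that does not meet the core of the twin node. So all beams together contain at most $\mu^{-28}$ chords.

Consecutive chords of a beam are separated by a wall edge of length at most $\gamma=\mu^{100}$. By~\eqref{eq:turn} the direction changes by $O(\mu^{47})$ between them, and thus by $O(\mu^{19})$ along the whole beam. The wall edges of the beam have total length $O(\mu^{72})$. So the beam advances steadily in the direction of any one of its chords, for which we take the lead if the beam contains it. In particular it is not closed, and its total sideways movement is $O(M\mu^{19})$.

(b) Every point has degree two in $T$, and the terminals are the only points with an odd number of wall edges. Hence the number of chords and missing wall edges that leave the core of $z$ has the parity of the number of terminals in it. So has the degree of $z$ in $B$. It remains to show that any two edges of $B$ at $z$ are opposite up to $O(\sqrt\mu)$, since three directions cannot be pairwise almost opposite.

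By (a), each of the two beams advances within distance $2\rho_0$ of a half-line from $z$. Its vertices at distance between $2\rho_1$ and $\rho_4$ from $z$ therefore belong to one stretch of the beam that stays at distance between $\rho_1$ and $2\rho_4$. The vertices of this stretch lie on segments incident with $z$, and they are seen from $z$ within an angle $O(\mu)$. So they lie on a single wall, and the stretch contains no chord. Thus it consists of at most one wall edge.

It follows that for some $i\in\{1,2,3\}$ neither beam has a vertex at a distance in $[2\rho_i,\rho_{i+1}]$ from $z$. Each beam then has a chord that starts within $2\rho_i$ of $z$ and ends beyond $\rho_{i+1}$. For these two chords~\eqref{eq:turn} gives $|e+f|^2=O(\rho_i/\rho_{i+1})=O(\mu)$.
\end{proof}

A picture has at most $M$ nodes, and $M\sqrt\mu=M^{-4}$. So we obtain:

\begin{observation}\label{obs:straight}
If (E) holds, then along any trail of $B$ whose inner nodes differ from the twin node, the direction changes by $O(M^{-4})$ in total. In particular, such a trail is not closed.
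\end{observation}

\subsection{Resolving the junctions}\label{sec:resolve}

We treat the junctions one by one in order of decreasing size, and call them \emph{resolved} afterwards. An unresolved junction is \emph{exposed} if it is a top junction or its host is resolved. We maintain three invariants.
\begin{itemize}
\item[(I1)] Every exposed junction is confined.
\item[(I2)] For every resolved junction, $T$ has two chords, its \emph{sides}, that run along its two horizontal or its two vertical sides. At a terminal, a side ends in that terminal. At the corner $O_G$ of an exposed guest $G$, it is the lead of $G$. At the corner $O_G$ of a resolved guest $G$, it ends in the twin of $G$, and this twin is an edge of $T$.
\item[(I3)] Every other chord lies within $4g_G$ of $O_G$ for an exposed junction $G$, or within $\mu/2$ of a bend in the global drawing or in the picture of a resolved junction, in the units of that picture.
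\end{itemize}
By (I3), the set of points within $\mu$ of such a bend is left by exactly two edges of $T$, both of them wall edges. So this set forms a subpath of $T$.

\begin{lemma}\label{lem:start}
The invariants hold when no junction is resolved.
\end{lemma}
\begin{proof}
Any two points of $P$ are connected by a sequence of points of $P$ with steps of length at most $\gamma$. By Lemma~\ref{lem:basic}(b), no exchange gains more than $2\gamma$. So (E) holds for the global drawing. Each core contains an even number of terminals. By Lemma~\ref{lem:beams}(b) the edges of $B$ form disjoint cycles, and by Observation~\ref{obs:straight} there are none. So every chord lies within $2\rho_0$ of a node. Lemma~\ref{lem:confine} now applies to all top junctions.
\end{proof}

Now assume the invariants, and let $J$ be the largest unresolved junction. It is exposed and hence confined. We use the notation of Section~\ref{sec:beams} for its picture, so the unit of length is $g_J$. The next lemma says that two cycles can almost always be rejoined at negligible cost.

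\begin{lemma}\label{lem:patch}
An exchange of two chords in $\mathcal C$ has gain $O(\gamma)$, unless $J$ is a guest and the exchange creates a cycle that consists only of points of its twin.
\end{lemma}
\begin{proof}
Suppose the gain exceeds a sufficiently large constant times $\gamma$. Color the points of $P$ according to the two resulting cycles. By Lemma~\ref{lem:basic}(b), points at distance at most $\gamma$ have the same color. For each unresolved $G\ne J$ we have $g_G\le\beta$ in our units, so all points within $4g_G$ of $O_G$ have one color.

Every arc has one color. Indeed, its wall edges in $T$ survive the exchange. By the invariants, a missing wall edge either has length at most $\gamma$, or has both ends in one of the subpaths at the bends, and these subpaths survive as well.

Next consider a resolved junction $K$ outside the knot of $J$. Its two sides survive. Their ends are within $O(\beta)$ of the corners of $K$, and $\omega_K\le\beta$ in our units. So replacing them by the other pair of sides costs $O(\beta)$. By Lemma~\ref{lem:basic}(b) both sides have the same color. Going from guests to hosts, we see that in each knot other than that of $J$ all incident arcs have the same color. By Lemma~\ref{lem:blueprint}, all arcs have the same color, say black.

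The twin of an unresolved guest other than $J$ is within $\gamma$ of an arc, so it is black. The twin of a resolved guest lies on a maximal subpath of $T$ that consists of twins of resolved guests. At most one of the two edges leaving this subpath is the lead of $J$. The other one survives and leads to a point already known to be black. So only points of the twin of $J$ can have the second color.
\end{proof}

\begin{lemma}\label{lem:E}
Condition (E) holds for the picture of $J$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:patch}, condition (E) can fail only if $J$ is a guest and $T$ goes from a point $a$ through one or both points of its twin to a point $c$, where $a$ and $c$ are outside the twin and $|ac|\le1/3$. Then neither of the two edges is the lead. By (F3), $a$ and $c$ have distance at least $1-O(\gamma)$ from $O_J$. So going directly from $a$ to $c$ saves at least $5/3-O(\gamma)$.

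Insert the skipped points into the lead. If $z=(z_1,z_2)$ is its near end, this costs at most $\varphi(z)+O(\mu)$, where $\varphi(z)=|z|+\max(z_1,z_2)$, because the lead has direction $(1,0)$ or $(0,1)$ up to $O(\mu)$. We have $\varphi\le1$ on the square, and hence $\varphi\le1.4$ within distance $1/5$ of it. On the rays, up to distance $4$, we have $\varphi\le4(1-\sin40^\circ)<1.43$. So the insertion costs less than $3/2$, and we have found a $3$-swap of positive gain.
\end{proof}

\begin{lemma}\label{lem:step}
The invariants still hold when $J$ is declared resolved.
\end{lemma}
\begin{proof}
A guest replaces one terminal by three. So the cores with an odd number of terminals are exactly those at the corners of $J$ other than the twin node. By Lemma~\ref{lem:beams}, these corners and $\infty$ are the nodes of degree one in $B$. The twin node has degree two or four, since no other point is close to the twin. By Observation~\ref{obs:straight}, the edges of $B$ form almost straight paths whose ends are corners of $J$ or $\infty$.

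Within the picture, each of these paths stays within $O(M^{-4})$ of $Q_J$. By (F2) and (F3), and since there are finitely many frames, a point of the frame within distance $\delta\geq\gamma$ of $Q_J$ is within $O(\delta)$ of a corner. So the paths have no inner nodes, and each is a single beam. By Lemma~\ref{lem:beams}(a), a beam between two corners has all its vertices within $O(\rho_0)$ of these two corners. It has exactly one \emph{long} chord, which goes from one corner to the other.

Suppose that $J$ is a top junction. The two long chords do not cross, so they run along opposite sides.

Suppose that $J$ is a guest. If the twin node has degree four, then its beams end at $q_1$, $q_2$, $q_3$, and $\infty$. The two edges at the twin point that is joined to $q_3$ form an angle of at most $136^\circ$. Moving this point next to the other twin point gains $\Omega(1)$, which is impossible. So the twin node has degree two, and the twin is an edge of $T$.

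We claim that the beam from $\infty$ ends at the twin node. Assume instead that it ends at $q_i$, so that the twin is joined to the other two corners. By symmetry let the lead point in direction $(0,1)$. Its near end is within $O(M^{-4})$ of a corner $q=(q',q'')$. Here $q=q_i$, or else $i=3$ and $q=q_1$. Let $y=q_3$ if $i\ne3$, and $y=q_1$ if $i=3$. Exchange the lead with the long chord from the twin to $y$, in the way that joins the twin to the far end of the lead. Up to $O(M^{-4})$, the gain is
\[|y|-|y-q|-q''\ \ge\ \sqrt2-1 .\]
No resulting cycle consists only of twin points, so this contradicts Lemma~\ref{lem:patch}.

The beam from $\infty$ to the twin node passes no other corner, so it consists of the lead alone. The other two long chords match the four corners of $J$ and do not cross. So they too run along opposite sides.

In both cases the long chords are the sides of $J$. Apart from them, the lead, and the twin edge, every chord in $\mathcal C$ lies within $O(\rho_0)$ of a bend or a corner. Near a terminal of $J$ all points lie on one wall, so no chord has both ends there. As the terminal itself needs a chord, the side ends in it. At a corner where a guest is attached to $J$, Lemma~\ref{lem:confine} shows that this guest is confined, with the side as its lead. This proves (I1)--(I3).
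\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:standard}]
By Lemmas~\ref{lem:start} and~\ref{lem:step}, the invariants hold with all junctions resolved. By (I3), $T$ follows each arc from one terminal to the other, except that it may permute points near the bends. The remaining edges are described by (I2).
\end{proof}

\section{Correctness of the reduction}\label{sec:correct}

\subsection{The length of a standard tour}

A \emph{state} assigns a value $o_J\in\{\pm1\}$ to every junction and a \emph{sign} $s_G\in\{\pm1\}$ to every guest. It defines a union of cycles on $P$ as follows. The arcs are traversed as in $T$, and each twin is an edge. We use the vertical sides of $J$ if $o_J=+1$, and call $J$ \emph{open}. Otherwise we use the horizontal sides and call $J$ \emph{closed}. At a guest $G$, the side of the host ends in $O_G+s_G\eps_G(-1,1)$, in local coordinates, and the side of $G$ ends in the other twin point. By Theorem~\ref{thm:standard}, $T$ itself is given by a state. Define
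\begin{equation}\label{eq:phi}
\Phi=\sum_{J\text{ open}}\omega_J-\sum_{G\text{ guest}}\eps_G\,s_G\,\big(o_{H(G)}+\kappa_G\,o_G\big).
\end{equation}

\begin{lemma}\label{lem:length}
There is a number $C$ such that the length of every state differs from $C+\Phi$ by at most $\gamma\emin/10$.
\end{lemma}
\begin{proof}
Consider a side of a junction with length $\ell$, unit direction $e$, and unit normal $e^\perp$. If its endpoints are displaced by vectors with difference $d$, where $|d|\le\ell/2$, then its length becomes
\begin{equation}\label{eq:taylor}
\ell+\langle d,e\rangle+\frac{\langle d,e^\perp\rangle^2}{2\ell}+r(d),\qquad r(0)=0,\quad|\nabla r(d)|=O(|d|^2/\ell^2).
\end{equation}
The terms $\ell$ add up to a constant plus the costs of the open junctions.

At a guest $G$, the side of the host leaves $O_G$ in direction $(0,1)$ if the host is open, and $(1,0)$ otherwise. Displacing its end by $s_G\eps_G(-1,1)$ contributes $-\eps_Gs_Go_{H(G)}$ to the linear terms. The side of $G$ leaves in direction $(\sin\theta,-\cos\theta)$ or $(-\cos\theta,\sin\theta)$. Its end has the opposite displacement, which contributes $-\eps_Gs_G\kappa_Go_G$.

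The remaining terms add up to $O(m\emax^2/\beta^m)=O(m\beta^2\emax)=O(m\beta)\,\gamma\emin$.
\end{proof}

Regard the junctions as edges of a multigraph on the loops. If the open junctions form a spanning tree, then the state is a tour, because opening them one by one merges two cycles at each step.

\begin{lemma}\label{lem:proper}
In $T$, every island owns exactly one open junction.
\end{lemma}
\begin{proof}
Between any two states, the second sum in~\eqref{eq:phi} changes by at most $5W\lambda$. The extra cost at a gate is at most $W\lambda$. By Lemma~\ref{lem:length} the length therefore decreases if we close one or two junctions. It also decreases if we close one junction and open another whose owner is an earlier loop.

The open junctions of $T$ connect all loops. Suppose that one of them, $J$, lies on a cycle of open junctions, and close it. This is an exchange of positive gain, so it splits $T$ into two cycles. Some other open junction has one side on each of them. Otherwise each loop would lie entirely on one of the cycles, and the remaining open junctions would force this to be the same cycle for all loops. Closing that junction too gives a shorter tour by a $4$-swap. Hence the open junctions form a spanning tree.

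Suppose that an island $L$ owns no open junction, and let $J$ be a junction owned by $L$. The tree path from $L$ to the parent of $J$ starts with a junction $J'$ that is owned by a later loop. Closing $J'$ and opening $J$ gives another spanning tree, and thus a shorter tour by a $4$-swap. So every island owns an open junction. The tree has as many edges as there are islands, and the lemma follows.
\end{proof}

Parents precede owners, so any choice of one open junction per island is a spanning tree. We may therefore \emph{flip an island}, that is, change the values of both junctions it owns, by a $4$-swap. We may also \emph{flip a twin}, that is, change its sign, by a $2$-swap. By Lemma~\ref{lem:length},
\begin{equation}\label{eq:stable}
\text{no flip in $T$ decreases $\Phi$ by $\gamma\emin$ or more.}
\end{equation}
For a vertex or gate $h$ put $x_h=o_{J_h^1}$. We call $x=(x_u)_{u\in V}$ the \emph{cut of $T$}.

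\subsection{The wires in a 4-optimal tour}

\begin{lemma}\label{lem:control}
In $T$, both steering guests of a data guest $G$ have sign $t_G(x)$.
\end{lemma}
\begin{proof}
For a guest $G'$ on a control wire we have $|o_{H(G')}+\kappa_{G'}o_{G'}|\ge\gamma$. By~\eqref{eq:stable}, $s_{G'}$ is the sign of this expression. So $s_{G'}=o_{H(G')}$ if $G'$ is a tail, where $\kappa_{G'}<1$. Likewise $s_{G'}=o_{G'}$ if $G'$ is the last guest, where $\kappa_{G'}>1$.

Consider an island of a control wire, with tail $G'$. Its two junctions have equal cost. It occurs in two further terms of $\Phi$. One is $-\eps_{G'}\kappa_{G'}s_{G'}o_{G'}$, and the other has absolute value at most $\eps_{G'}/9$. So $o_{G'}=s_{G'}$ by~\eqref{eq:stable}. It follows that a control wire with $j$ islands that starts at $J_h^1$ ends with the sign $(-1)^jx_h$.

The junctions of vertices and gates are even. By Observation~\ref{obs:parity}, the wires that enter a gate $h$ thus end with the negated values of its inputs. Let $s_1$, and possibly $s_2$, be these signs, and let $\eps$ be the common value $\eps_{G'}$ of the last guests. The coefficient of $x_h$ in $\Phi$ is $-\eps s_1$ for one input and $\eps(1-s_1-s_2)$ for two inputs, up to at most $\eps/5$ from the outgoing wires. By~\eqref{eq:stable}, $x_h=+1$ exactly if all $s_i$ are $+1$. So every gate computes the NOR of its inputs.

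If $G$ is even, then its output gate has value $-t_G(x)$ and its two wires have an odd number of islands. If $G$ is odd, then the value is $t_G(x)$ and the numbers of islands are even. In both cases the last signs are $t_G(x)$.
\end{proof}

\begin{lemma}\label{lem:twin}
Let $G$ be a data guest with host $H$, and let $t=t_G(x)$. If $o_H=t$ or $o_G=t$, then $s_G=t$.
\end{lemma}
\begin{proof}
Suppose $s_G=-t$, and flip the twin. This changes one side of $H$ and one side of $G$. We apply~\eqref{eq:taylor} to both. Since $\kappa_G=1$, the linear terms change by $-2\eps_Gt(o_H+o_G)\le0$.

The side of $G$ ends in the twin of a steering guest, whose sign is $t$ by Lemma~\ref{lem:control}. We work in the local coordinates of $G$. If $G$ is closed, the side is horizontal and leads to $q_1$, where the local coordinates have the second axis reflected. Its ends are displaced vertically by $-s_G\eps_G$ and $-t\emin$. If $G$ is open, the side is vertical and leads to $q_2$, where the first axis is reflected. Its ends are displaced horizontally by $s_G\eps_G$ and $t\emin$. In both cases the quadratic term is $(s_G\eps_G-t\emin)^2/(2\ell)$ with $\ell\le2g_G$. So the flip decreases it by at least $\eps_G\emin/g_G$.

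The nonlinear terms for the side of $H$ change by $O(\eps_G\emax/g_H)$, and the remainder for the side of $G$ changes by $O(\eps_G\emax^2/g_G^2)$. We have $g_G\le\beta g_H$, $\emax\le\beta g_G$, and $\beta\emax=\gamma\emin$. So both changes are $O(\gamma)\,\eps_G\emin/g_G$. The flip therefore shortens $T$, a contradiction.
\end{proof}

\subsection{PLS-completeness for \texorpdfstring{$k\ge4$}{k >= 4}}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
We scale the set $P$ from Section~\ref{sec:constr} to integer coordinates. Let $T$ be a $4$-optimal tour. Its cut $x$ can be read off in polynomial time. Suppose that $x$ is not locally optimal, and let $u$ be the first unhappy vertex.

Consider the data wire of an edge $uv$. We show by induction, going from $v$ to $u$, that $s_G=t_G(x)$ for all its guests and $o_J=t_J(x)$ for all junctions owned by its islands.

At the twin of a guest $G$, the junction on the side of $v$ has value $t_G(x)$, by induction and by the definition of the targets. Lemma~\ref{lem:twin} gives $s_G=t_G(x)$.

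At an island, the twin on the side of $v$ has the right sign by induction. Suppose that the island has the wrong values, and flip it. Its two junctions have equal cost. The term of the twin on the side of $v$ decreases by $2\lambda w_{uv}$, and the term of the twin on the side of $u$ increases by at most $2\lambda w_{uv}$. The island owns at least one data guest, and by Lemma~\ref{lem:control} the term of each of its steering guests decreases by $2\emin$. This contradicts~\eqref{eq:stable} and completes the induction.

Let the wire join $J_u^i$ and $J_v^i$. It has an odd number of islands by Observation~\ref{obs:parity}. So its twin at $J_u^i$ has sign $-o_{J_v^i}$, and the term of $\Phi$ that couples this twin with $J_u^i$ equals
\[\lambda w_{uv}\,o_{J_u^i}\,o_{J_v^i}=\lambda w_{uv}x_ux_v .\]
This holds for all edges at $u$ at once. The two junctions of $u$ have equal cost. The only other term that involves them comes from a control wire and has absolute value at most $\lambda/10$. So flipping the island of $u$ decreases $\Phi$ by at least
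\[2\lambda\sum_{uv\in E}w_{uv}x_ux_v-\frac\lambda5\ \ge\ \frac95\,\lambda .\]
This contradicts~\eqref{eq:stable}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Membership in PLS was shown in Section~\ref{sec:prelim}. For $k\ge4$ every $k$-optimal tour is $4$-optimal. So Theorem~\ref{thm:red} gives a PLS-reduction from the problem in Theorem~\ref{thm:ET}, where tours that are not standard are mapped to an arbitrary cut.
\end{proof}

\section{Conclusion}\label{sec:concl}

For every fixed $k\ge4$, finding a $k$-optimal tour in the Euclidean plane is as hard as any problem in PLS. The cases $k=2$ and $k=3$ are left open.

Our proof uses the fourth edge in two ways. It lets a variable move its open junction over a long distance, which makes crossings possible. It also lets us repair an exchange that splits the tour at a place far from that exchange, which forces the beams to be straight. Both uses rely on swaps that consist of two separate alternating cycles, and no swap of at most three edges has this form. A hardness proof for $3$-opt in the plane would have to replace both mechanisms.

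\end{document}
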